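\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\tO}{\widetilde O}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Cut-off Jastrow Factors and Linear-Scaling Quantum Algorithms for Coulombic Electronic Structure}
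\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the cost of solving the electronic Schr\"odinger equation on a quantum computer grows with the size of the molecule. Let $H$ be the Coulomb Hamiltonian on $\R^{3N}$ of $N$ electrons and $L$ clamped nuclei with bounded charges and a fixed minimal separation, and set $n=N+L$. The known bounds for grid and plane-wave methods grow at least like $N^{3/2}$, even at fixed resolution and with free access to memory. We prove that, on a quantum random-access machine, the exact continuum problem has linear cost up to logarithmic factors. States of energy $O(n)$ are propagated for a time $t$ in $\tO(n(1+t))$ operations. The ground-state energy of a neutral molecule is computed with total error $\eps$ in $\tO(n/\eps)$ operations, given a trial state of constant overlap. No spectral gap, screening property or regularization is assumed. Without random access, the counts are multiplied by $n$. The proof uses a cut-off Jastrow factor and a multiscale expansion of the Coulomb tail to write $H$ as a sum of squares, up to a constant of order $n$. After division by a diagonal weight, this factorization can be sampled in polylogarithmic time, and two Neumann series recover first the resolvent and then $H$ itself.
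\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The particles in a molecule interact through a potential that is singular at short distances and decays slowly at long distances. With $N$ electrons and $L$ clamped nuclei, the total energy is the operator
\begin{equation}\label{eq:H}
H=-\Delta+\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i,\ell}\frac{Z_\ell}{|x_i-R_\ell|}
+\sum_{\ell<\ell'}\frac{Z_\ell Z_{\ell'}}{|R_\ell-R_{\ell'}|}
\end{equation}
on $L^2(\R^{3N})$, with domain $H^2(\R^{3N})$. We put $n=N+L$ and assume throughout that
\begin{equation}\label{eq:nuclei}
0<Z_\ell\le Z_*,\qquad |R_\ell-R_{\ell'}|\ge d_*>0\quad(\ell\ne\ell'),
\end{equation}
with $Z_*$ and $d_*$ independent of $n$.

Feynman \cite{Fey} asked for simulations whose cost is proportional to the space-time volume of the simulated system. For a molecule, this means a cost proportional to $n$ per unit of time. We ask whether such linear scaling is possible for the exact operator \eqref{eq:H}. Two features stand in the way. In a compact sample, the attractive and repulsive parts of the potential energy are each of order $n^{5/3}$, although their sum is of order $n$. Moreover, the cusps of the wave function force the resolution to increase with $n$ if the error on the total energy is to stay fixed.

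Our main result answers the question positively for a quantum computer with random access to its memory. At bounded energy per particle, time evolution and energy estimation take respectively
\begin{equation}\label{eq:main}
\tO\bigl(n(1+t)\bigr)\qquad\text{and}\qquad\tO(n/\eps)
\end{equation}
operations on $\tO(n)$ qubits. Here $\tO$ hides logarithmic factors, and all errors are measured against the continuum problem. The description of the molecule already has length of order $n$ when the system is neutral.

\subsection{State of the art}

For lattice Hamiltonians with bounded finite-range interactions, nearly linear cost was achieved by Haah, Hastings, Kothari and Low \cite{HHKL}. For Coulomb systems, the work that followed Kassal et al.\ \cite{Kas} mostly concerns grids or plane waves with a momentum cut-off $k$. Per unit of time or of inverse precision, and up to subpolynomial factors, the best bounds known to us are the following.
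\begin{itemize}
\item The interaction-picture method of Babbush, Berry, McClean and Neven \cite{BBMN} takes $N^2k$ steps.
\item The sum-of-squares method of Dutkiewicz et al.\ \cite{Dut}, for ground-state energies, takes $N^{3/2}k+Nk^{3/2}$ steps.
\item The quantum fast multipole method of Berry et al.\ \cite{FMM}, based on the Trotter bounds of \cite{LSTT}, takes $N^{2/3}k+k^2$ steps, each of which acts on all the electrons.
\end{itemize}
In each case a step costs about $N$ gates. Even for fixed $k$, and even if random access reduced the steps of the first two methods to unit cost, none of these bounds is below $N^{3/2}$. Random access was already used by Childs et al.\ \cite{CLLLZ}, together with a multipole method, for a regularized interaction. Recent progress for atomic-orbital bases is due to G\"unther and Harrow \cite{GH}.

In the continuum, $k$ cannot be fixed. Berry, Tikku, Simon and Babbush \cite{BTSB} prove an energy error $O(k^{-3})$, and credit an independent result to Fang and Zhang. If one grants these methods an error as small as $Nk^{-3}$, then $k=(N/\eps)^{1/3}$, and each of the three gate bounds for energy estimation is at least $N^2\eps^{-4/3}$.

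Our starting point comes from regularity theory. Ehrlacher \cite{Ehr} uses the cut-off Jastrow factor of \cite{FHHS} to replace the Coulomb singularities by bounded first-order coefficients, localized in the collision variables. After division by the resolvent weight, these are controlled by dyadic estimates on absolute values, and a Neumann series recovers the high frequencies. This gives Barron regularity of every order $s<2$ for the Jastrow quotient; see \cite{MY} for sharpness. We turn this scheme into an algorithm. The link is that an estimate involving only absolute values of matrix elements can be realized by coherent sampling, as in the quantum walks of Szegedy \cite{Sze} and of Berry and Childs \cite{BC}.

Several other ingredients are borrowed. Writing the Coulomb energy as a sum of squares goes back to Onsager \cite{Ons} and, scale by scale, to Fefferman and de la Llave \cite{FdL}; it is used algorithmically in \cite{Dut}. Gaussian expansions of the kernel are standard \cite{BM}. So is multilevel diagonal preconditioning \cite{DK}, which has quantum versions for elliptic equations \cite{Bag,DP}. Preconditioned many-body resolvents appear in \cite{TAWL}, and simulation restricted to low energies in \cite{ZS}. We take sum trees from \cite{GR,KP} and the storage of sparse quantum data from \cite{Amb,BLPS}. The new ingredient is the many-body weight \eqref{eq:Lambda}. It is bounded by the total energy, it dominates every matrix element that has to be sampled, and it can be updated in polylogarithmic time when one electron moves.

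\subsection{Contributions}

\begin{enumerate}
\item We construct a diagonal weight, in a product wavelet basis, that is equivalent to $H+Cn$ up to logarithmic factors, uniformly in the number of particles.
\item We show that, on states of energy $O(n)$, the Hamiltonian has a block encoding with normalization $\tO(n)$ that takes only polylogarithmically many operations.
\item We deduce the linear bounds \eqref{eq:main}. With one- and two-qubit gates alone, the same algorithm estimates the exact ground-state energy in $\tO(n^2/\eps)$ gates.
\end{enumerate}

\section{Preliminaries}

Section~\ref{sec:model} describes the machine, Section~\ref{sec:wav} the basis, and Section~\ref{sec:jas} the Jastrow factor. Constants $C$ depend only on $Z_*$, $d_*$ and the choice of wavelets.

Two parameters are fixed until the final proof: an integer energy scale $\mu\ge n$, and a precision level $J$. The latter is a power of two that exceeds a sufficiently large multiple of $\log(2\mu)$. We write $X\lesssim Y$ for $X\le CJ^CY$. An error is \emph{negligible} if it is $\lesssim\mu^C2^{-J}$. A procedure is \emph{fast} if it takes $\lesssim1$ operations.

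\subsection{The machine and its block encodings}\label{sec:model}

An \emph{operation} is a one- or two-qubit gate, an elementary classical step, or a random-access gate
\[
\ket k\ket y\ket{z_1\cdots z_m}\longmapsto\ket k\ket{z_k}\ket{z_1\cdots z_{k-1}\,y\,z_{k+1}\cdots z_m}.
\]
This is the model of \cite{Amb,BLPS}. A random-access gate can be replaced by $O(m\log m)$ one- and two-qubit gates.

\begin{definition}[Fast block]
An operator $B$ is a fast block if, up to a negligible error in norm, $B=P'\cU P$, where $\cU$ is a fast unitary and $P,P'$ project onto sets of computational basis states with fast membership tests.
\end{definition}

\begin{lemma}\label{lem:calc}
Adjoints, and products and arithmetic means of $\lesssim1$ fast blocks with uniform bounds, are fast blocks. If $B$ is a fast block, so is $1-B^*B$. If $B$ is a self-adjoint fast block, the controlled unitary $e^{-i\tau B}$ can be applied in $\lesssim1+|\tau|$ operations, with error at most $1+|\tau|$ times a negligible quantity.
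\end{lemma}

\begin{proof}
For an adjoint, reverse the circuit. For a product, record each intermediate test on a fresh qubit. For a mean, prepare a uniform superposition of indices, apply the selected circuit, and undo the superposition. Next, $P-(P'\cU P)^*(P'\cU P)=P\cU^*(1-P')\cU P$.

For the last claim, we make the block exactly self-adjoint by averaging it with its adjoint. By \cite{LC,GSLW}, for $|\tau|\le1$ the controlled exponential is implemented with error $2^{-J}$, ancillas restored, by $O(J)$ controlled uses of $\cU^{\pm1}$ and of the tests. We iterate this step.
\end{proof}

A \emph{sampler} is a fast unitary that, up to a negligible error, maps $\ket\xi\ket0$ to $\ket\xi\sum_\omega p(\omega|\xi)^{1/2}\ket\omega$, where $p(\cdot|\xi)$ is a probability distribution. The outcome $\omega$ lists all the random choices made. A sequence of $\lesssim1$ uniform choices from fast computable integer intervals is an example.

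\begin{lemma}[Blocks from samplers]\label{lem:sample}
Let $B=\sum_e\kappa_e\ket{\xi'_e}\bra{\xi_e}$ be a finite sum, acting on the span of a set of basis states with a fast membership test. Suppose that we have a forward and a backward sampler, and that each term $e$ is assigned a forward outcome $\omega_e$, of probability $p_e>0$ given $\xi_e$, and a backward outcome $\omega_e'$, of probability $q_e>0$ given $\xi_e'$. Assume the following.
\begin{enumerate}
\item The maps $e\mapsto(\xi_e,\omega_e)$ and $e\mapsto(\xi'_e,\omega'_e)$ are injective. A fast reversible procedure recognizes the pairs $(\xi_e,\omega_e)$ and transforms them into $(\xi'_e,\omega'_e)$.
\item The ratio $\kappa_e/\sqrt{p_eq_e}$ is fast to compute with negligible error, and $|\kappa_e|^2\le\alpha^2p_eq_e$ for some $\alpha\ge1$.
\end{enumerate}
Then $B/\alpha$ is a fast block.
\end{lemma}

\begin{proof}
Run the forward sampler and flag the outcomes that belong to no term. On the others, rotate a qubit so that its amplitude on $\ket0$ is $\kappa_e/(\alpha\sqrt{p_eq_e})$, and pass to $(\xi_e',\omega_e')$. Finally run the backward sampler in reverse. On the subspace where the flags and the outcome register vanish, the term $e$ contributes the amplitude $\kappa_e/\alpha$.
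\end{proof}

\subsection{The wavelet basis}\label{sec:wav}

We fix a real orthonormal Daubechies basis $(\varphi_a)$ of $L^2(\R^3)$ of class $C^3$. It consists of scaling functions of size $1$ and wavelets of sizes $1,\frac12,\frac14,\ldots$. The function $\varphi_a$ has a size $s_a\le1$ and a position $c_a\in s_a\Z^3$. It is supported in a cube $S_a\ni c_a$ of diameter $d_1s_a$, where $d_1$ is a constant. We use the standard estimates \cite{Dau,Mey}
\begin{equation}\label{eq:wav}
|\nabla^k\varphi_a|\le Cs_a^{-3/2-k},\qquad
C^{-1}\|f\|_{H^k}^2\le\sum_as_a^{-2k}|\langle\varphi_a,f\rangle|^2\le C\|f\|_{H^k}^2
\end{equation}
for $k=0,1,2$. The values of the one-dimensional generators and of their derivatives at a point with $m$ binary digits are obtained by multiplying $m$ fixed matrices with algebraic entries \cite[Chapter~7]{Dau}. They are therefore computable in polynomial time.

Let
\[
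\cI_J=\{a:\ s_a\ge2^{-J},\ |c_a|\le2^J\}.
\]
This set has at most $2^{CJ}$ elements, and a given point belongs to $S_a$ for at most $CJ$ of them. Let $\cH_J\subset H^2(\R^{3N})$ be the span of the products $\varphi_{a_1}\otimes\cdots\otimes\varphi_{a_N}$ with $\ba=(a_1,\ldots,a_N)\in\cI_J^N$, and let $\Pi_J$ be the orthogonal projection onto it. A state of $\cH_J$ is stored through its coefficients, on $O(NJ)$ qubits. The spins occupy $N$ further qubits on which nothing acts, and we omit them from the notation. Antisymmetry always refers to positions and spins together.

\subsection{The cut-off Jastrow factor}\label{sec:jas}

We split the Coulomb kernel as
\[
\frac1{|y|}=u(y)+g(y),\qquad u(y)=\frac{\operatorname{erfc}|y|}{|y|},\qquad
g(y)=\frac2{\sqrt\pi}\int_0^1e^{-\sigma^2|y|^2}\,d\sigma .
\]
Let $\chi$ be a piecewise polynomial function of class $C^3$ on $[0,\infty)$, equal to $1$ near $0$ and to $0$ beyond $d_*/2$. For $x\in\R^3$, set
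\[
F(x)=-\frac12\sum_\ell Z_\ell\,\chi(|x-R_\ell|)\,|x-R_\ell|,\qquad
w=C_0-\sum_\ell Z_\ell u(\cdot-R_\ell)-\Delta F-|\nabla F|^2 .
\]
The function $\sum_iF(x_i)$ is the electron--nucleus part of the Jastrow factor in \cite{FHHS,Ehr}. The electron--electron part will not be needed, since a repulsive potential is already a square.

With $r=|y|$, we have $\Delta(r\chi)=2\chi/r+4\chi'+r\chi''$ in the sense of distributions. The singularities in $w$ therefore cancel. By \eqref{eq:nuclei} and the Gaussian decay of $u$, the functions $\nabla F$, $w$ and $\nabla w$ are bounded uniformly in $L$. We choose the constant $C_0$ so that $w\ge1$, and define
\[
Df=\bigl(\nabla f-f\nabla F,\ \sqrt w\,f\bigr)\in L^2(\R^3;\mathbb C^4).
\]
The first component is $e^F\nabla(e^{-F}f)$. For $f\in H^1(\R^3)$, an integration by parts gives
\begin{equation}\label{eq:D}
\|Df\|^2=\int|\nabla f|^2+\Bigl(C_0-\sum_\ell Z_\ell u(x-R_\ell)\Bigr)|f|^2\,dx .
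\end{equation}
Since $\nabla F$ is bounded and $w\ge1$, we also have
\begin{equation}\label{eq:Dlow}
\|f\|_{H^1}\le C\|Df\| .
\end{equation}

\section{A one-electron model result}\label{sec:one}

We first explain the sampling mechanism for one electron. Let $h=2^{-J''}$, where $J''$ is a sufficiently large constant multiple of $J$. We identify a vector $\sum_xv(x)\ket x$ on the grid $h\Z^3$ with the step function equal to $h^{-3/2}v(x)$ on $x+[0,h)^3$. This identification is isometric.

The nuclei are stored according to the cube of side $d_*/2$ that contains them. Only those within distance $J$ of $x$ matter for $w(x)$ and $\nabla F(x)$, up to an error $Ce^{-J^2/2}$. Hence $D\varphi_a(x)$ is fast to evaluate at a grid point.

\begin{proposition}[One electron]\label{prop:one}
On the span of $(\varphi_a)_{a\in\cI_J}$, let $s$ be the operator $s\varphi_a=s_a\varphi_a$. Then $(Ds)^*(Ds)\ge C^{-1}$, and $Ds/\alpha$ is a fast block for some $\alpha\lesssim1$.
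\end{proposition}

\begin{proof}
The lower bound follows from \eqref{eq:wav} and \eqref{eq:Dlow}. The function $D\varphi_a$ is supported in $S_a$ and bounded by $Cs_a^{-5/2}$. At distance more than $\sqrt h$ from the nuclei, its gradient is at most $2^{CJ}h^{-1/2}$. It is therefore within $2^{CJ}h^{1/2}$ in $L^2$ of the step function given by its grid values, where we set $\nabla F(R_\ell)=0$. Summing over $\cI_J$, we see that $Ds$ differs negligibly from
\[
\sum_{a\in\cI_J}\ \sum_{x\in S_a\cap h\Z^3}\ \sum_{k=1}^4h^{3/2}s_a\,(D\varphi_a)_k(x)\,\ket{x,k}\bra a .
\]
Each coefficient satisfies $|\kappa|^2\le C(h/s_a)^3$. Given $a$, choose $k$ and $x\in S_a\cap h\Z^3$ uniformly, so that $p\ge C^{-1}(h/s_a)^3$. Given $(x,k)$, choose $a\in\cI_J$ uniformly among the indices with $x\in S_a$, so that $q\ge(CJ)^{-1}$. Lemma~\ref{lem:sample} applies with $\alpha^2=CJ$.
\end{proof}

\section{A global resolvent argument for the many-body problem}

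We turn to arbitrary $N$. The input consists of the nuclear charges and coordinates, given as binary numbers with at most $J_0$ digits, and of a normalized state $\phi\in\cH_{J_0}$, given as a quantum register. The notation $\tO$ hides a fixed power of
\begin{equation}\label{eq:logs}
J_0+\log\frac{\cE(2+t)}{\eps\gamma},
\end{equation}
with $\gamma=1$ in part (i) below and $t=0$ in part (ii).

\begin{theorem}[Cost proportional to the energy]\label{thm:main}
Assume \eqref{eq:nuclei}, and let $\cE\ge n$ and $0<\eps<1$. The following tasks can be performed on $\tO(n)$ qubits.
\begin{enumerate}
\item[(i)] For $t\ge0$, one can produce, in $\tO(n+\cE t)$ operations, a state whose trace distance to $e^{-itH}\phi$ is at most $\eps+2\|\one_{(\cE,\infty)}(H)\phi\|$.
\item[(ii)] Suppose that the restriction of $H$ to antisymmetric states has a normalized ground state $\psi$ of energy $E_0\le\cE$. Suppose also that $\phi$ is antisymmetric and $|\langle\phi,\psi\rangle|\ge\gamma>0$. From $O(\gamma^{-2})$ copies of $\phi$, one can compute $E_0$ within $\eps$, with probability at least $2/3$, in $\tO(\cE/(\gamma^2\eps))$ operations.
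\end{enumerate}
\end{theorem}

\begin{corollary}[Linear scaling]\label{cor:lin}
For a neutral molecule with integer nuclear charges, part (ii) takes $\tO(n/(\gamma^2\eps))$ operations. Every input state with mean energy $\langle\phi,H\phi\rangle=O(n)$ can be propagated with error $\eps$ in $\tO(n(1+t/\eps^2))$ operations. If $\phi$ is within $\eps$ of the spectral subspace $\{H\le\cE\}$ with $\cE=O(n)$, then $\tO(n(1+t))$ operations give error $3\eps$. Without random-access gates, all counts are multiplied by $\tO(n)$.
\end{corollary}

\begin{remark}[Role of the energy assumption]
Only the total energy is constrained. An energy of order $n$ allows one electron to have momentum of order $\sqrt n$, or $\sqrt n$ electrons to gather in a unit ball. No uniform local bound on the velocity, the density or the electric field is therefore available. The algorithm directs its work to wherever the energy is located, and this is the purpose of random access.
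\end{remark}

\paragraph{Proof strategy.}
We first write $H$, shifted by a constant, in the form $\cA^*\cA$. We then define a diagonal weight $\Lambda$ and prove that $\Lambda\lesssim\cA^*\cA$. Next we show that $\cA\Lambda^{-1/2}$ is a fast block after division by a power of $J$. Its condition number is then a power of $J$, and a short Neumann series gives the resolvent. A second Neumann series inverts the resolvent on the energy window.

\subsection{The Hamiltonian as a sum of squares}

A \emph{cell} is a pair $Q=(r,z)$, where $r\in[2^{-J},4^J]$ is a power of two and $z\in r\Z^3$. The following auxiliary lemma is proved in the appendix.

\begin{lemma}[Multiscale expansion of the tail]\label{lem:tail}
There are real Lipschitz functions $g_\nu$ such that
\[
\Bigl|g(x-y)-\sum_\nu g_\nu(x)g_\nu(y)\Bigr|\le C2^{-J}\qquad\text{for all }x,y\in\R^3 .
\]
Each index $\nu$ is attached to a cell $(r,z)$ with $r\ge1$, and
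\[
\operatorname{supp}g_\nu\subset B(z,2r),\qquad|\nabla g_\nu|\lesssim r^{-3/2}.
\]
At most $\lesssim1$ indices are attached to each cell. Listing them, and evaluating $g_\nu$ to $O(J)$ digits, are fast.
\end{lemma}

Denote by $y_1,\ldots,y_n$ the positions of all the particles. Put $e_k=1$ for an electron and $e_k=-Z_\ell$ for the nucleus $\ell$, and define
\[
U=\sum_{i<j}u(x_i-x_j),\qquad W=\frac12\sum_{k,l=1}^ne_ke_l\,g(y_k-y_l),\qquad
\rho_\nu=\sum_{k=1}^ne_kg_\nu(y_k).
\]
We have $W\ge0$, because Gaussians are positive definite. Since $g(0)=2/\sqrt\pi$, identity \eqref{eq:D} gives, in the sense of forms,
\begin{equation}\label{eq:K}
K:=H+c=\sum_iD_i^*D_i+U+W\ge0,
\end{equation}
where $D_i$ acts on $x_i$ and
\[
c=C_0N+\frac1{\sqrt\pi}\Bigl(N+\sum_\ell Z_\ell^2\Bigr)-\sum_{\ell<\ell'}Z_\ell Z_{\ell'}u(R_\ell-R_{\ell'}).
\]
By \eqref{eq:nuclei}, $|c|\le Cn$, and $c$ can be computed with negligible error in $\lesssim n$ operations.

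Let $K_J=\Pi_JK\Pi_J$, acting on $\cH_J$. For $f\in\cH_J$, set
\begin{equation}\label{eq:A}
\cA f=\Bigl(\sqrt\mu\,f,\ \ (D_if)_i,\ \ \bigl(\sqrt{u(x_i-x_j)/2}\,f\bigr)_{i\ne j},\ \ \bigl(\rho_\nu f/\sqrt2\bigr)_\nu\Bigr).
\end{equation}
Lemma~\ref{lem:tail} gives $|W-\frac12\sum_\nu\rho_\nu^2|\le Cn^22^{-J}$, and hence
\begin{equation}\label{eq:AA}
\|\cA^*\cA-(K_J+\mu)\|\le Cn^22^{-J}.
\end{equation}

\subsection{The diagonal weight}

We say that a wavelet index $a$ belongs to the cell $Q=(r,z)$, and write $a\in Q$, if
\[
s_a\le r\qquad\text{and}\qquad|c_a-z|\le(2+2d_1)\,r .
\]
An index belongs to at most $C$ cells of each scale. For a configuration $\ba$, define
\[
m_Q=\#\{i:a_i\in Q\},\qquad\bar\rho_\nu=\sum_ig_\nu(c_{a_i})-\sum_\ell Z_\ell g_\nu(R_\ell),
\]
and put $\theta_Q=\min\{r^{-1},r^{-3}\}$. The weight is
\begin{equation}\label{eq:Lambda}
\Lambda=\mu+\sum_is_{a_i}^{-2}+\sum_Q\theta_Qm_Q^2+\sum_\nu\bar\rho_\nu^{\,2}.
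\end{equation}
We regard these functions of $\ba$ as diagonal operators. The last sum retains the cancellation between electrons and nuclei. The preceding sum has no cancellation, but at large scales it carries the dipolar factor $r^{-3}$.

\begin{proposition}[The energy controls the weight]\label{prop:weight}
On $\cH_J$, we have $\Lambda\lesssim K_J+\mu$.
\end{proposition}

\begin{proof}
{\bfseries Step 1: sizes.} Applying \eqref{eq:wav} and \eqref{eq:Dlow} in each variable gives
\[
\sum_is_{a_i}^{-2}\le C\sum_iD_i^*D_i\le CK .
\]

{\bfseries Step 2: occupation numbers.} Let $P_Q$ be the projection in $L^2(\R^3)$ onto the closed span of $(\varphi_a)_{a\in Q}$, and let $P_Q^{(i)}$ be its action on $x_i$. Then
\[
m_Q^2=\sum_iP_Q^{(i)}+\sum_{i\ne j}P_Q^{(i)}P_Q^{(j)} .
\]
Since $\sum_{Q\ni a}\theta_Q\le Cs_a^{-1}\le Cs_a^{-2}$, the contribution of the first sum is controlled by Step~1.

Functions in the range of $P_Q$ are supported in the ball with centre $z$ and diameter $C_1r$, where $C_1=4+6d_1$. Hence $P_Q$ is at most the operator of multiplication by the indicator of this ball. For a fixed scale $r$, it follows that
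\begin{equation}\label{eq:pairs}
\sum_{Q\text{ of scale }r}\theta_Q\sum_{i\ne j}P_Q^{(i)}P_Q^{(j)}
\le C\min\{r^{-1},r^{-3}\}\sum_{i\ne j}\one_{|x_i-x_j|\le C_1r}.
\end{equation}
If $C_1r\le1$, the right-hand side is at most $CU$, because $u(y)\ge(C|y|)^{-1}$ for $|y|\le1$.

If $C_1r>1$, partition $\R^3$ into cubes of side $1/2$, and let $N_k$ be the number of points $x_i$ in the $k$-th cube. Each cube is within distance $C_1r$ of at most $Cr^3$ cubes. Using $2N_kN_l\le N_k^2+N_l^2$, we bound the right-hand side of \eqref{eq:pairs} by $C\sum_kN_k^2\le C(N+U)$. There are $O(J)$ scales, so
\begin{equation}\label{eq:occ}
\sum_Q\theta_Qm_Q^2\lesssim K_J+\mu\qquad\text{on }\cH_J .
\end{equation}

{\bfseries Step 3: charges.} Let $\nu$ be attached to $Q=(r,z)$. Define $\Gamma_\nu\varphi_a=(g_\nu-g_\nu(c_a))\varphi_a$ for $a\in\cI_J$, and $\Gamma_\nu\varphi_a=0$ otherwise. On $\cH_J$,
\begin{equation}\label{eq:split}
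\rho_\nu=\bar\rho_\nu+\sum_i\Gamma_\nu^{(i)} .
\end{equation}
We have $|g_\nu-g_\nu(c_a)|\lesssim r^{-3/2}$ on $S_a$, and at most $CJ$ of the cubes $S_a$, $a\in\cI_J$, overlap at any point. Thus $\|\Gamma_\nu\|^2\lesssim r^{-3}=\theta_Q$. Moreover,
\begin{equation}\label{eq:local}
x\in S_a\cap S_{a'}\ \text{ and }\ g_\nu(x)\ne g_\nu(c_a)\quad\Longrightarrow\quad a,a'\in Q .
\end{equation}
Indeed, one of the points $x,c_a$ lies in $B(z,2r)$, both cubes have diameter at most $d_1$, and $r\ge1$.

It follows that $\Gamma_\nu=P_Q\Gamma_\nu P_Q$. Hence $\sum_i\Gamma_\nu^{(i)}$ preserves each joint eigenspace of the projections $P_Q^{(j)}$, and on such an eigenspace at most $m_Q$ of its terms are non-zero. For $f\in\cH_J$, we obtain
\[
\sum_\nu\|\bar\rho_\nu f\|^2\lesssim\sum_\nu\|\rho_\nu f\|^2+\sum_Q\theta_Q\|m_Qf\|^2 .
\]
The two sums on the right are controlled by \eqref{eq:AA} and \eqref{eq:occ}.
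\end{proof}

\subsection{Storing the weight}\label{sec:memory}

Let $J'$ be a large constant multiple of $J$, and let the exponent $J''$ in $h=2^{-J''}$ be a large constant multiple of $J'$. We now allow configurations whose entries belong to $\cI_{J'}$ or are blank. Blank entries do not contribute to any sum.

The \emph{sum tree} of a family of non-negative numbers, indexed by bit strings of length $O(J)$, lists for every prefix the sum of the numbers whose index has that prefix. It provides a sampler for the distribution proportional to the family: one draws the bits in order, computing each rotation angle from two entries of the tree \cite{GR,KP}.

For a configuration $\ba$, the memory contains the following data, each at a fixed address of $O(J)$ bits:
\begin{enumerate}
\item the nuclear data, the entries $a_i$, the number of entries in $\cI_J$, and the numbers $\bar\rho_\nu$;
\item the sum trees of $(s_{a_i}^{-2})_i$, of $(\theta_Qm_Q^2)_Q$ and of $(\bar\rho_\nu^{\,2})_\nu$;
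\item for each cell $Q$, the sum tree of $(\one_{a_i\in Q})_i$, whose root is $m_Q$.
\end{enumerate}
Only $2^{O(J)}$ cells can contribute, so addresses of this length suffice. Each summand of $\bar\rho_\nu$ is rounded to a multiple of $h$ by a fixed rule, and all later additions and squarings are exact. The memory is thus a function of $\ba$ alone and retains no trace of earlier moves.

Each particle affects $\lesssim1$ entries. This has two consequences. First, only $\lesssim n$ memory bits are non-zero. Second, there is a fast reversible \emph{exchange} of $a_i$ with a work register, with $i$ itself held in a work register. One subtracts the contribution of $a_i$, swaps the registers, and adds the contribution of the new entry. To update a square, one subtracts its old value along the path to the root, changes the underlying number, and adds the new square. If the work register holds neither a valid index nor a blank, the exchange does nothing.

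From now on, the memory is accessed only by reading and by exchanges. It therefore always remains in the span of the contents just described, and we take this span, tensored with $\lesssim1$ work qubits, as the state space. In it, membership in $\cH_J$ is tested by reading one counter. Loading a state of $\cH_J$ takes $L$ nuclear insertions and $N$ exchanges, hence $\lesssim n$ operations. Unloading is the reverse procedure.

The address space is very large, but it need not be physically present. The next lemma is a variant of constructions in \cite{Amb,BLPS}, and is proved in the appendix.

\begin{lemma}[Sparse memory]\label{lem:hash}
Consider a computation of at most $2^J$ operations on an initially empty memory with addresses of $O(J)$ bits. Assume that at most $m\le2^J$ memory bits are non-zero in every basis state that occurs. Then the memory can be replaced by $\lesssim m$ qubits, with $\lesssim1$ operations per access and an error $C2^{-J}$ in trace distance.
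\end{lemma}

\subsection{Dyadic sampling estimates}

\begin{proposition}[The weighted factor]\label{prop:factor}
There is $1\le\alpha\lesssim1$ such that $B=\alpha^{-1}\cA\Lambda^{-1/2}$ is a fast block.
\end{proposition}

\begin{proof}
{\bfseries Step 1: reduction to a finite sum.} We discretize $D\varphi_a$ as in Section~\ref{sec:one}. We replace
\[
\sqrt{u(x-y)/2}\;\varphi_a(x)\varphi_{a'}(y),\qquad a,a'\in\cI_J,
\]
by its values at the grid points with $\sqrt h\le|x-y|\le J$, and by zero at the other grid points. For $|x-y|\ge\sqrt h/2$, its gradient is at most $2^{CJ}h^{-3/4}$. Since $u(y)\le1/|y|$ and $u$ has Gaussian decay, the $L^2$ error is at most $2^{CJ}(h^{1/4}+e^{-J^2/4})$.

For $\rho_\nu$ we use \eqref{eq:split}. The function $\Gamma_\nu\varphi_a$ is supported in $S_a$ and has $H^1$ norm at most $2^{CJ}$. By \eqref{eq:wav}, restricting its expansion to $\cI_{J'}$ causes an error at most $2^{CJ-J'}$. We then replace each of its coefficients by a Riemann sum on $h\Z^3$, with an error at most $2^{CJ'}h$ per coefficient.

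At most $2^{CJ}$ indices $\nu$ and input indices $a,a'$ are involved, and there are at most $N^2$ choices of electrons. Choosing first $J'$ and then $J''$ as announced, we make the total error negligible in operator norm. The same holds for the rounding in $\bar\rho_\nu$ and $\Lambda$, because $\|\cA\|\le2^{CJ}$ and $\Lambda\ge1$. Below we use the stored values.

The operator $\cA\Lambda^{-1/2}$ is now a finite sum of terms of five types. We apply Lemma~\ref{lem:sample}. Both samplers begin by choosing a type uniformly. We have to prove $|\kappa|^2\lesssim pq$ for each term. Throughout, $\Lambda$ is evaluated at the input configuration.

{\bfseries Step 2: the two diagonal types.} For $\kappa=\sqrt{\mu/\Lambda}$, no further choice is needed. For $\kappa=\bar\rho_\nu/\sqrt{2\Lambda}$, draw $\nu$ from the tree of $(\bar\rho_\nu^{\,2})$. Then $p\gtrsim\bar\rho_\nu^{\,2}/\Lambda$. The output $(\nu,\ba)$ determines the term, so $q\gtrsim1$.

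{\bfseries Step 3: the terms of $D_i$.} The output consists of $(i,x,k)$ and the configuration with the entry $a=a_i$ made blank. We have $|\kappa|^2\le Ch^3s_a^{-5}/\Lambda$. Draw $i$ from the tree of $(s_{a_i}^{-2})$, and continue as in Proposition~\ref{prop:one}. This gives $p\gtrsim s_a^{-2}\Lambda^{-1}(h/s_a)^3$ and $q\gtrsim1$.

{\bfseries Step 4: the collision terms.} The output consists of $(i,j,x,y)$ and the configuration with $a=a_i$ and $a'=a_j$ made blank. The backward sampler chooses $a,a'\in\cI_J$ uniformly subject to $x\in S_a$ and $y\in S_{a'}$. Thus $q\gtrsim1$.

The forward sampler draws a cell $Q$ from the tree of $(\theta_Qm_Q^2)$, and then two electrons $i,j$ of $Q$, uniformly and independently. Each such triple has probability at least $\theta_Q/\Lambda$. Suppose that $s_a\le s_{a'}$; in the other case the roles of the electrons are exchanged. The sampler chooses a power of two $\varrho\in[\sqrt h,J]$ and a grid point $x\in S_a$, both uniformly. Finally, it chooses a grid point $y$ uniformly in
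\[
x+[-\varrho,\varrho]^3\quad\text{if }\varrho\le s_{a'},\qquad\qquad S_{a'}\quad\text{if }\varrho>s_{a'} .
\]

To a given term we assign the following outcome. The number $\varrho$ satisfies $\varrho/2<|x-y|\le\varrho$. The cell is $Q=(r,z)$, where $r=\max\{\varrho,s_{a'}\}$ and $z$ is the point of $r\Z^3$ nearest to $x$, with a fixed rule for ties. Both $a$ and $a'$ belong to $Q$, since $|x-z|\le r$ and $|y-z|\le2r$. As $r\le J$, we have $\theta_Q\gtrsim1/r$. Consequently
\[
|\kappa|^2\le\frac{Ch^6}{\Lambda\,\varrho\,s_a^3s_{a'}^3},\qquad
p\gtrsim\frac{h^6}{\Lambda\,r\,s_a^3\min\{\varrho,s_{a'}\}^3}.
\]
The ratio $|\kappa|^2/p$ is $\lesssim(\varrho/s_{a'})^2\le1$ if $\varrho\le s_{a'}$, and $\lesssim1$ if $\varrho>s_{a'}$.

{\bfseries Step 5: the terms of $\Gamma_\nu^{(i)}$.} The output consists of $\nu$ and the configuration in which $a=a_i$ is replaced by $a'\in\cI_{J'}$. There is one term for each grid point $x\in S_a\cap S_{a'}$, with
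\[
\kappa=\frac{h^3}{\sqrt{2\Lambda}}\,\varphi_{a'}(x)\bigl(g_\nu(x)-g_\nu(c_a)\bigr)\varphi_a(x),\qquad
|\kappa|^2\lesssim\frac{\theta_Q}{\Lambda}\Bigl(\frac h{s_a}\Bigr)^3\Bigl(\frac h{s_{a'}}\Bigr)^3,
\]
where $Q$ is the cell of $\nu$. By \eqref{eq:local}, we may restrict the sum to $a,a'\in Q$. Then $m_Q$ has the same value before and after the move.

The forward sampler draws $Q$ as in Step~4. It then chooses uniformly an index $\nu$ attached to $Q$, an electron $i$ of $Q$, a grid point $x\in S_a$, and an index $a'\in\cI_{J'}$ with $x\in S_{a'}$. The backward sampler knows $\nu$, and hence $Q$. It chooses uniformly an electron $i$ of $Q$, a grid point $x\in S_{a'}$, and an index $a\in\cI_J$ with $x\in S_a$. Therefore
\[
p\gtrsim\frac{\theta_Qm_Q}{\Lambda}\Bigl(\frac h{s_a}\Bigr)^3,\qquad
q\gtrsim\frac1{m_Q}\Bigl(\frac h{s_{a'}}\Bigr)^3,
\]
and again $|\kappa|^2\lesssim pq$.

{\bfseries Step 6: reversibility.} Whenever a choice has to be made from an empty set, the sampler returns a default outcome that belongs to no term. In each type, a term is specified by its input and a record of $O(J)$ bits, listing the electrons, wavelet indices, grid points and labels involved. This record can be computed from the input and the forward outcome, or from the output and the backward outcome, and it determines both outcomes. We may thus compute the record, erase the forward outcome, perform at most two exchanges, write the output labels and the backward outcome, and erase the record. The numbers $\kappa,p,q$ are computed from the record and $\lesssim1$ memory entries. Since $p,q\ge2^{-CJ}$, it suffices to use $O(J)$ digits. All hypotheses of Lemma~\ref{lem:sample} are satisfied.
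\end{proof}

\subsection{Comparison with the continuum}

Set
\[
G=\mu(K+\mu)^{-1},\qquad G_J=\mu(K_J+\mu)^{-1}.
\]
Let $\eta(x)=\eta_0(2^{-J}|x|)$ on $\R^{3N}$, where $\eta_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ beyond $1/2$. Put $\Theta=\Pi_J\eta$.

\begin{lemma}\label{lem:cont}
The norm $\|G_J\Theta-\Theta G\|$ is negligible.
\end{lemma}

\begin{proof}
We use the norms $\|f\|_{H^k}=\|(1-\Delta)^{k/2}f\|$. Hardy's inequality gives $\|(K+\Delta)f\|\le Cn^2\|f\|_{H^1}$. By interpolation, $\|f\|_{H^2}\le C(\|Kf\|+n^4\|f\|)$. Also, the norm $\|f\|_\mu=\|(K+\mu)^{1/2}f\|$ satisfies $\|f\|\le\|f\|_\mu\le C\mu\|f\|_{H^1}$.

Let $\|f\|=1$ and $v=\eta Gf$. Since $|\nabla\eta|\le C2^{-J}$ and $|\Delta\eta|\le CN4^{-J}$, these bounds yield $\|v\|_{H^2}\le C\mu^C$ and
\begin{equation}\label{eq:comm}
\|(K+\mu)v-\mu\eta f\|=\|[\Delta,\eta]Gf\|\le C\mu^C2^{-J}.
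\end{equation}
Let $T=\sum_is_{a_i}^{-2}$ in the full product basis. By \eqref{eq:wav}, $\|Tv\|\le CN\|v\|_{H^2}$. Because of the support of $v$, every configuration occurring in $(1-\Pi_J)v$ contains a wavelet of size less than $2^{-J}$, so $T\ge4^J$ on it. Hence
\[
\|(1-\Pi_J)v\|_{H^1}\le C\|T^{1/2}(1-\Pi_J)v\|\le C2^{-J}\|Tv\|\le C\mu^C2^{-J}.
\]
The vector $v_J=(K_J+\mu)^{-1}\Pi_J(K+\mu)v$ is the orthogonal projection of $v$ onto $\cH_J$ for the norm $\|\cdot\|_\mu$. Therefore
\[
\|v_J-\Theta Gf\|\le\|v_J-v\|_\mu\le\|(1-\Pi_J)v\|_\mu,
\]
which is negligible. By \eqref{eq:comm}, $\|v_J-G_J\Theta f\|$ is negligible as well.
\end{proof}

\subsection{The Neumann argument}

For $\beta\ge1$, put $M=\lceil2\beta J\rceil$ and $\lambda=\mu M/\beta\le3J\mu$, and define, for $E\ge0$,
\[
\Phi(E)=\frac\mu\beta\sum_{k=0}^{M-1}\Bigl(1-\frac{\mu}{\beta(E+\mu)}\Bigr)^k .
\]
The function $\Phi$ is increasing and takes values in $[0,\lambda]$. Summing the geometric series gives
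\begin{equation}\label{eq:Phi}
|\Phi(E)-E-\mu|\le2\mu e^{-J}\qquad\text{for }0\le E\le\mu .
\end{equation}

\begin{proposition}[The Hamiltonian on the energy window]\label{prop:neumann}
There is $1\le\beta\lesssim1$ such that $\Phi(K_J)/\lambda$ is a fast block. Moreover, $\delta:=\|\Phi(K_J)\Theta-\Theta\Phi(K)\|$ is negligible.
\end{proposition}

\begin{proof}
Let $B$ be as in Proposition~\ref{prop:factor}. After doubling $\alpha$, we have $\|B\|\le1$. By \eqref{eq:AA} and Proposition~\ref{prop:weight}, $B^*B\ge1/b$ for an integer $b$ with $\alpha\le b\lesssim1$. The Neumann sum
\[
Y=\frac1{bJ}\sum_{k=0}^{bJ-1}(1-B^*B)^k
\]
is a fast block by Lemma~\ref{lem:calc}, and it differs from $(bJ\,B^*B)^{-1}$ by at most $e^{-J}$. The diagonal contraction $(\mu/\Lambda)^{1/2}$ is a fast block, since $\Lambda$ is read from the roots of three trees. Hence $B_1=BY(\mu/\Lambda)^{1/2}$ is a fast block. Since $(B^*B)^{-1}=\alpha^2\Lambda^{1/2}(\cA^*\cA)^{-1}\Lambda^{1/2}$, we have, up to negligible errors,
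\[
B_1^*B_1=\frac{\alpha^2}{(bJ)^2}\,\mu\,(\cA^*\cA)^{-1}=\frac{G_J}\beta,\qquad\beta=\Bigl(\frac{bJ}\alpha\Bigr)^2 .
\]
By Lemma~\ref{lem:calc} again, $1-G_J/\beta$ is a fast block, and so is
\[
\frac{\Phi(K_J)}\lambda=\frac1M\sum_{k=0}^{M-1}\Bigl(1-\frac{G_J}\beta\Bigr)^k .
\]
Finally, $1-G_J/\beta$ and $1-G/\beta$ are contractions. Telescoping each power gives $\delta\le\mu(M/\beta)^2\|G_J\Theta-\Theta G\|$, and Lemma~\ref{lem:cont} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take an integer $\mu$ with $\cE+|c|\le\mu\le C\cE$. Let $J$ be the first power of two above a sufficiently large multiple of \eqref{eq:logs}. Every negligible error is then smaller than any prescribed fixed power of $\eps\gamma/(\mu(2+t))$. Moreover, $\eta=1$ on the support of $\phi$, so $\Theta\phi=\Theta^*\phi=\phi$. We load $\phi$ as in Section~\ref{sec:memory}, in $\lesssim n$ operations. Lemma~\ref{lem:hash} gives the bound on the number of qubits.

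(i) By Proposition~\ref{prop:neumann} and Lemma~\ref{lem:calc}, we can apply $e^{-it\Phi(K_J)}$, with error at most $\eps/4$, in $\lesssim1+\lambda t\lesssim1+\cE t$ operations. We then unload the state. Let $\phi_t=e^{-it\Phi(K)}\phi$. Duhamel's formula gives
\[
\|e^{-it\Phi(K_J)}\phi-\Theta\phi_t\|\le t\delta .
\]
In particular, $1\ge\|\eta\phi_t\|\ge\|\Theta\phi_t\|\ge1-t\delta$. Since $(1-\eta)^2\le1-\eta^2$, both $\|(1-\eta)\phi_t\|^2$ and $\|(1-\Pi_J)\eta\phi_t\|^2$ are at most $2t\delta$. Thus $\|\Theta\phi_t-\phi_t\|\le2\sqrt{2t\delta}$.

On the spectral subspace $\{H\le\cE\}$, we have $0\le K\le\mu$. By \eqref{eq:Phi},
\[
\|\phi_t-e^{-it(c+\mu)}e^{-itH}\phi\|\le2t\mu e^{-J}+2\|\one_{(\cE,\infty)}(H)\phi\| .
\]
Adding these errors proves (i).

(ii) Let $\widetilde E=\Phi(E_0+c)$. On antisymmetric states, $K_J\ge E_0+c$ by the variational principle. Since $\Phi$ is increasing, $\Phi(K_J)\ge\widetilde E$ there.

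Let $P$ be the spectral projection of $\Phi(K_J)$ onto $[\widetilde E-\eps/4,\widetilde E+\eps/4]$. From $\|(\Phi(K_J)-\widetilde E)\Theta\psi\|\le\delta$ we get $\|(1-P)\Theta\psi\|\le4\delta/\eps$. Hence
\[
\gamma\le|\langle\phi,\Theta\psi\rangle|\le\|P\phi\|+4\delta/\eps,
\]
and so $\|P\phi\|\ge\gamma/2$.

Apply phase estimation \cite{NC} to $e^{-i\Phi(K_J)/\lambda}$, whose eigenphases lie in $[-1,0]$. With the usual median amplification, it measures $\Phi(K_J)$ within $\eps/4$, with failure probability at most $\gamma^2/100$, in $\lesssim\lambda/\eps$ operations. Repeat this on $\lceil12/\gamma^2\rceil$ copies of $\phi$, one after the other, and keep the smallest result. With probability at least $1-e^{-3}-13/100$, it lies within $\eps/2$ of $\widetilde E$. After the implementation errors are included, this probability remains above $2/3$. By \eqref{eq:Phi}, subtracting $c+\mu$ gives $E_0$ within $\eps$.
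\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
For a neutral molecule, place $Z_\ell$ normalized smooth radial orbitals with disjoint supports in $B(R_\ell,d_*/2)$, taking translates of a fixed family. In their Slater determinant, the exchange terms vanish. By Newton's theorem, distinct atoms do not interact. Hence $E_0\le CL$, and we may take $\cE=Cn$.

Next, \eqref{eq:K} and Markov's inequality give, for $\cE>|c|$,
\[
\|\one_{(\cE,\infty)}(H)\phi\|^2\le\frac{\langle\phi,H\phi\rangle+c}{\cE+c}.
\]
The second claim follows by taking $\cE=O(n/\eps^2)$, and the third is part (i) of the theorem. Finally, each random-access gate acts on $\tO(n)$ qubits and can be replaced by $\tO(n)$ elementary gates.
\end{proof}

\section{Conclusion}

On a quantum random-access machine, the electronic Schr\"odinger equation with exact Coulomb interactions can be simulated at a cost proportional, up to logarithms, to the number of particles and to the simulated time, as long as the energy per particle is bounded. The Jastrow factor absorbs the attractive singularities into a first-order operator at the price of a constant per electron. The remaining terms are sampled according to the energy they carry.

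Three limitations should be kept in view. As in other phase estimation methods, the trial state is part of the input. The power of the logarithm is large, and we make no practical claim. Finally, the linear bound uses random access: we do not know whether a linear number of one- and two-qubit gates suffices.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:tail}}

\begin{proof}
In the integral defining $g$, the interval $[0,2^{-J}]$ contributes at most $C2^{-J}$. On each interval $[2^{-k-1},2^{-k}]$, $0\le k<J$, use the $J$-point Gauss--Legendre rule. The disc with centre $\frac34\,2^{-k}$ and radius $\frac12\,2^{-k}$ lies in the sector $|\arg\sigma|\le\pi/4$, where $|e^{-\sigma^2|y|^2}|\le1$. On the interval, the Taylor polynomial of degree $2J-1$ thus has error at most $C4^{-J}$, uniformly in $y$. The rule integrates this polynomial exactly and has positive weights $w_\sigma$. Therefore
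\[
\Bigl|g(y)-\frac2{\sqrt\pi}\sum_\sigma w_\sigma e^{-\sigma^2|y|^2}\Bigr|\le C2^{-J},\qquad\sum_\sigma w_\sigma\le1 .
\]

Fix a node $\sigma\in[2^{-k-1},2^{-k}]$, so that $w_\sigma\le2^{-k}$, and put $\tau=2^k/J$. We use the identity
\[
2|x-\zeta|^2+2|y-\zeta|^2=|x-y|^2+4\Bigl|\zeta-\frac{x+y}2\Bigr|^2 .
\]
Since $\sigma\tau\le1/J$, Poisson summation gives
\[
\Bigl(\frac{2\sigma\tau}{\sqrt\pi}\Bigr)^3\sum_{\zeta\in\tau\Z^3}e^{-2\sigma^2|x-\zeta|^2}e^{-2\sigma^2|y-\zeta|^2}
=e^{-\sigma^2|x-y|^2}\bigl(1+O(e^{-\pi^2J^2/4})\bigr).
\]
For $\nu=(\sigma,\zeta)$, define
\[
g_\nu(x)=\Bigl(\frac{2w_\sigma}{\sqrt\pi}\Bigr)^{1/2}\Bigl(\frac{2\sigma\tau}{\sqrt\pi}\Bigr)^{3/2}
\bigl(e^{-2\sigma^2|x-\zeta|^2}-e^{-2J^2}\bigr)_+ .
\]
The truncation changes a product of two Gaussians by at most $e^{-2J^2}$ times their sum. Its total effect is thus $O(e^{-2J^2})$, which proves the approximation.

Attach $\nu$ to the cell $(r,z)$, where $r=2^{k+1}J\le4^J$ and $z$ is the point of $r\Z^3$ nearest to $\zeta$, with a fixed rule for ties. The support of $g_\nu$ has radius $J/\sigma\le r$, so it lies in $B(z,2r)$. Also $|\nabla g_\nu|\le C2^{-3k/2}\lesssim r^{-3/2}$, and a cell carries $O(J^7)$ indices. The nodes and weights are computed once, classically, to $O(J)$ digits. The rest is elementary arithmetic.
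\end{proof}

\subsection{Proof of Lemma~\ref{lem:hash}}

\begin{proof}
We may take $m$ to be a power of two. Put $k=8J$, and choose classically a $k$-wise independent hash function from the addresses to $m$ buckets. A random polynomial of degree less than $k$ over a binary field, followed by truncation of its value, is such a function and is fast to evaluate.

Each bucket has room for $k-1$ addresses. It stores, in increasing order, the addresses of the non-zero bits that are hashed to it. For a fixed memory content, the probability of an overflow is at most
\[
m\binom mk m^{-k}\le\frac m{k!}\le2^{-7J}.
\]
In the absence of overflow, the representation is unique.

To perform an access, move the relevant bucket to the work space, exchange the work bit with the bit that indicates whether the address is in the list, and move the bucket back. Do nothing if the list is malformed or would overflow. This is a fast computable involution, so it has a fast reversible circuit.

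The states of the original computation do not depend on the hash function. At each step, the expected norm of their overflowing part is therefore at most $2^{-7J/2}$. The error made in a step is at most the sum of these norms before and after it. Summing over at most $2^J$ steps and averaging over the hash function proves the lemma.
\end{proof}

\end{document}
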